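\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\overline{\mathbb D}}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\pd}{\partial}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\grad}{\operatorname{grad}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\begin{document}

\title[Distance differences from a small set of sources]
{Distance differences from an arbitrarily small set of sources determine a simple surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

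\begin{abstract}
It is known that the boundary distance difference functions of the points of an open set $U$ in a Riemannian manifold determine the metric on $U$. We prove that on a simple surface they determine the metric everywhere, however small $U$ is. The competing surface is only required to have a strictly convex boundary. No analyticity is assumed, and no distances between boundary points are given. Combined with a recent local theorem for the X-ray transform, the result allows one to replace $U$ by an arbitrarily short curve that is not a geodesic. The proof rests on a unique continuation property of fiberwise holomorphic first integrals of the geodesic flow.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected Riemannian manifold with boundary $F$, interior $M^\circ$ and distance $d$. To a point $x\in M$ we assign the function $r_x=d(x,\cdot)|_F$ and the \emph{distance difference function}
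$$
 \D(x)(s,s')=r_x(s)-r_x(s'),\qquad s,s'\in F .
$$
If $x$ is the focus of an earthquake with unknown origin time, then $\D(x)$ is what one reads from the first arrivals on $F$. Suppose that we are given the unlabeled set of functions $\D(U)$, where $U\subset M$ is an unknown set of sources. How much of $M$ does it determine?

Lassas and Saksala \cite{LS} introduced data of this type and showed that a closed manifold is determined when the sources fill it. Ivanov \cite{I1} localized their theorem: sources in an open set $U$ determine the metric on $U$. Observations on a boundary were treated in \cite{HS,I1}, and without any condition on the boundary in \cite{I2}. See \cite{HILS} for discrete sets of sources and \cite{PS} for receivers on a part of the boundary. In these results the metric is recovered where the sources are.

Earthquakes, however, occupy a small part of the Earth, and one records them in order to learn about the rest. Away from the sources the problem changes its nature. The data no longer provide a copy of the unknown region, only lengths of some geodesics that cross it. This resembles the boundary rigidity problem of Michel \cite{Mi}, except that most geodesics are missing. At a point far from $U$, the measured rays form a narrow cone of directions.

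We show that in dimension two these rays are enough.

\subsection*{Definitions and statement of the results}
All metrics are $C^\infty$. A compact connected surface is \emph{simple} if its boundary is strictly convex and its geodesics are non-trapped and have no conjugate points. Such a surface is a disc in which any two points are joined by a unique geodesic. When two surfaces $M_1,M_2$ are said to share the boundary $F$, their boundaries are identified as smooth curves only. The induced metrics on $F$ are not assumed equal. Indices $1,2$ refer to the respective surface.

\begin{theorem}\label{t:main}
Let $M_1$ and $M_2$ be compact connected Riemannian surfaces sharing the boundary $F$. Assume that $M_2$ is simple and that $F$ is strictly convex in $M_1$. If
$$
 \D^1(U)\subset\D^2(M_2)
$$
for some nonempty open set $U\subset M_1$, then there is a Riemannian isometry $\phi\colon M_1\to M_2$ fixing $F$ pointwise.
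\end{theorem}

For example, if the arrival time differences from one tiny region agree with those of a Euclidean disc, then the whole surface is that disc. Some global hypothesis is necessary. Example \ref{ex} gives two non-isometric surfaces with equal data, in which all rays from $U$ are minimizing and sweep out the surface.

A one-parameter family of sources already suffices. In this case the data depend on as many variables as the metric.

\begin{theorem}\label{t:curve}
Theorem \ref{t:main} remains true if $U$ is a smooth regular curve in $M_1^\circ$ whose geodesic curvature is not identically zero.
\end{theorem}

Theorem \ref{t:main} contains the theorem of Pestov and Uhlmann \cite{PU} that simple surfaces are boundary rigid. Indeed, simple metrics with equal boundary distances have equal boundary jets in normal coordinates \cite{LSU}, so one can attach the same thin collar to both and let $U$ be its interior. Unlike \cite{PU}, our argument does not pass through the Calder\'on problem. The local rigidity theorems of \cite{SUV} in higher dimensions, and of the recent preprint \cite{Loc} for surfaces, use data of a different kind, namely short geodesics near a convex boundary point.

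Theorem \ref{t:curve} uses the local injectivity theorem from Paternain's preprint \cite{Pa}, which settles the linearized version of Michel's conjecture. Theorem \ref{t:main} relies on published results only. We do not prove the analogue of Theorem \ref{t:main} in dimensions $n\ge3$. It would imply Michel's conjecture in those dimensions, which is open.

\subsection*{Organization of the paper}
Section \ref{s:poles} collects metric preliminaries. In Section \ref{s:hol} we construct fiberwise holomorphic first integrals vanishing exactly on the geodesics through a given point. The tools there come from \cite{PU,SU,PSU}, and the complex-geometric viewpoint from \cite{LM,BP}. The main new step is Proposition \ref{p:uc} in Section \ref{s:uc}. It says that holomorphy of a first integral spreads from an open set, provided that the integral has a one-sided extension along a surrounding curve. Section \ref{s:ext} supplies such extensions. In Section \ref{s:metric} we prove Theorem \ref{t:main} by showing that the set of points $x$ with $\D^1(x)\in\D^2(M_2)$ cannot stop growing. Theorem \ref{t:curve} is proved in Section \ref{s:curve}.

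\section{Poles}\label{s:poles}

Let $M$ be a compact connected surface whose boundary $F$ is a strictly convex circle with parameter $s$. Shortest paths in $M$ are geodesics. They can meet $F$ only at their endpoints, and do so transversally. A \emph{ray} from $x\in M^\circ$ is a maximal geodesic starting at $x$. We call $x$ a \emph{pole} if all rays from $x$ reach $F$ and $\exp_x$ is a diffeomorphism of its domain onto $M$.

If $x$ is a pole, then $M$ is a disc, which we orient so that $s$ runs counterclockwise, and all rays from $x$ are minimizing. Let $v(x,s)\in S_xM$ be the direction of the ray ending at $s$. The map $s\mapsto v(x,s)$ is an orientation preserving diffeomorphism. Poles form an open set, on which $r_x(s)$ is smooth in $(x,s)$ and $\grad_x r_x(s)=-v(x,s)$. Every interior point of a simple surface is a pole.

\begin{lemma}\label{l:poles}
1. The function $r_x$ has a smooth upper support function at $s$ if and only if $x\ne s$.

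2. If $r_x$ is smooth, then $x$ is a pole.

3. If $x,x'$ are poles, then $\|\D(x)-\D(x')\|_\infty=2d(x,x')$.
\end{lemma}

\begin{proof}
1. If $x\ne s$, take $d(x,y)+r_y$, where $y$ is a point close to $s$ on a shortest path from $x$ to $s$. If $x=s$, then $r_x(s')\ge c|s'-s|$ near $s$, with $c>0$.

2. By the first part, $x\in M^\circ$ and the final velocity $v$ of any shortest path from $x$ to $s$ satisfies $\langle v,\pd_s\rangle=r_x'(s)$. Hence this path is unique and depends smoothly on $s$. Its initial direction defines a smooth map $F\to S_xM$, with a smooth left inverse given by the exit point. This map is therefore a diffeomorphism. So all rays from $x$ minimize up to $F$ and end at distinct points. They cover $M$ and meet only at $x$. There are no points conjugate to $x$ before $F$ by minimality, and none on $F$ because the exit map is a local diffeomorphism.

3. The triangle inequality gives $\le$. Equality is attained at the endpoints of the ray from $x$ through $x'$ and the ray from $x'$ through $x$.
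\end{proof}

For $M_1,M_2$ as in Theorem \ref{t:main}, set
$$
 E=\{x\in M_1^\circ:\ \D^1(x)\in\D^2(M_2)\}.
$$
This set is closed in $M_1^\circ$. If $x\in E$ and $\D^1(x)=\D^2(y)$, then $r^2_y-r^1_x$ is constant. By Lemma \ref{l:poles}, $y$ is an interior point, $x$ is a pole, $y$ is unique, and the resulting map $\phi\colon E\to M_2^\circ$, $\phi(x)=y$, preserves distances.

\begin{lemma}\label{l:rot}
Let $U\subset E$ be an open set or a smooth regular curve. Then $\phi|_U$ is smooth, $r^2_{\phi(x)}-r^1_x$ is locally constant in $x\in U$, and for every $x\in U$ the map $v_1(x,s)\mapsto v_2(\phi(x),s)$ is an orientation preserving isometry of unit circles.
\end{lemma}

\begin{proof}
Three distinct points of a circle are affinely independent. Hence for distinct $s_0,s_1,s_2$ the functions $\D^2(y)(s_j,s_0)$, $j=1,2$, are local coordinates on $M_2^\circ$, and $\phi|_U$ is smooth.

Let $x(t)$ be a unit speed curve in $U$ and $y(t)=\phi(x(t))$. Differentiating $r^2_{y(t)}=r^1_{x(t)}+\tau(t)$, we get
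$$
 \langle v_2(y,s),\dot y\rangle=\langle v_1(x,s),\dot x\rangle-\dot\tau,\qquad s\in F.
$$
Comparing the ranges of the two sides gives $\dot\tau=0$ and $|\dot y|=1$. Thus the oriented angles from $\dot x$ to $v_1$ and from $\dot y$ to $v_2$ have equal cosines. Both angles are orientation preserving diffeomorphisms $F\to\R/2\pi\mathbb Z$, so they coincide.
\end{proof}

We also need the following standard fact.

\begin{lemma}\label{l:tube}
An embedded geodesic segment $\ga$ without conjugate points in the interior of a surface lies in the interior of a simple subdomain.
\end{lemma}

\begin{proof}
Extend $\ga$ slightly, take Fermi coordinates $(t,y)$, and let $K(t)$ be the curvature along $\ga$. The first Dirichlet eigenfunction $\psi\ge0$ on the extended segment satisfies $\psi''+K\psi=-\mu\psi$ with $\mu>0$. The geodesic equation for graphs of bounded slope reads $y''=-Ky+O(y^2+|y|y'^2)$. Hence for small $\ep$ the lens $|y|\le\ep\psi(t)$ has strictly convex sides. Round off its two convex corners. As $\ep\to0$, geodesics in this domain with length bounded below become $C^1$-close to parts of the extended segment. So for small $\ep$ all geodesics are non-trapped and free of conjugate points.
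\end{proof}

\section{Holomorphic first integrals}\label{s:hol}

On an oriented surface with a positive orthonormal frame $e_1,e_2$, write unit vectors as
$$
 v(z)=\tfrac12(z+z^{-1})e_1+\tfrac1{2i}(z-z^{-1})e_2,\qquad z=e^{i\varphi}.
$$
The geodesic vector field $X$ satisfies $Xz=-i\omega(v)z$, where $\omega$ is the connection form. It shifts Fourier modes in $\varphi$ by $\pm1$. A \emph{first integral} is a smooth complex function $a$ with $Xa=0$. We also regard it as a function of an oriented geodesic.

A function is \emph{holomorphic over $x$} if its restriction to the unit circle at $x$ has no negative modes. It then extends to the closed disc $\DD=\{|z|\le1\}$. We say that $a$ is \emph{one-sided over a set $S$ at a unit vector $v$} if $a$ has a continuous extension, holomorphic in $z$, to a neighborhood of $v$ in $S\times\DD$. Neither notion depends on the frame.

Let $C$ be a curve with parameter $s$, speed $\ell(s)$ and unit tangent $T$. Choose the normal $\nu$ so that $(\nu,T)$ is positive. For a counterclockwise closed curve, $\nu$ points outward. A geodesic crossing $C$ in the direction $v=\cos\alpha\,\nu+\sin\alpha\,T$, $|\alpha|<\pi/2$, has coordinates $(s,\xi)$, where
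$$
 \xi=\langle v,\pd_s\rangle=\ell(s)\sin\alpha .
$$
Near such a vector, $|z|\le1$ corresponds to $\Im\alpha\ge0$, and hence to $\Im\xi\ge0$. So one-sidedness over $C$ means local extendability to $\Im\xi\ge0$. \emph{In the coordinates $(s,\xi)$ this condition does not involve the metric.}

The canonical $1$-form $\lambda$ of the unit tangent bundle equals $\xi\,ds$ over $C$, and $i_Xd\lambda=0$. Hence the area form $d\xi\wedge ds$ on the space of geodesics is independent of $C$.

In the rest of this section $N$ is a simple surface. Let $\HH_k\subset C^\infty(SN)$ be the space of functions all of whose modes are at least $k$, and let $\A(N)\subset\HH_0$ be the algebra of holomorphic first integrals.

\begin{lemma}\label{l:onto}
The map $X\colon\HH_0\to\HH_{-1}$ is onto and has a continuous right inverse.
\end{lemma}

\begin{proof}
This is known, see \cite{BP}. We recall the reduction to \cite{SU} and \cite[Theorem 4.1]{PSU}, which state that $Xh=f$ has a solution $h\in\HH_0$ whenever $f$ has only the modes $0,\pm1$. Given $f\in\HH_{-1}$, solve $Xu=f$ smoothly by integrating a compactly supported extension of $f$ along geodesics of a slightly larger simple surface. Let $u_+$ be the sum of the nonnegative modes of $u$. Then $f-Xu_+=X(u-u_+)$ has only the modes $-1,0$, and the quoted theorem applies. Finally, a continuous linear surjection of Fr\'echet spaces has a continuous, possibly nonlinear, right inverse \cite{Mic}.
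\end{proof}

Solving $Xh=i\omega$ and keeping the even modes of $h$, we obtain an odd first integral
$$
 \eta=ze^h\in\A(N),
$$
whose only zero in each fiber disc is $z=0$.

For $x\in N^\circ$ let $\Lambda_x\cong S_xN$ be the circle of oriented geodesics through $x$. Put $Y=\grad\frac12d(x,\cdot)^2$ and $\sigma_x(v)=\langle Y^\perp,v\rangle$, where $\perp$ is the rotation by $\pi/2$. The function $\sigma_x$ vanishes exactly on the vectors tangent to geodesics of $\Lambda_x$.

\begin{lemma}\label{l:w}
There are $h_x\in\HH_0$ and $\zeta_x\in\A(N)$, depending continuously on $x\in N^\circ$ in the $C^\infty$ topology, such that
$$
 w_x:=z\,\sigma_x\,e^{h_x}\in\A(N),\qquad \zeta_x|_{S_xN}=z .
$$
\end{lemma}

\begin{proof}
The symmetric tensor $Q=\nabla Y-\mathrm{Id}$ satisfies $QY=0$. Near $x$ the components $Y_1,Y_2$ are coordinates, and $Q_{12}$ vanishes on both coordinate axes. So $Q_{12}=-\kappa Y_1Y_2$ there, with $\kappa$ smooth. It follows that $Q=\kappa\,Y^\perp\otimes Y^\perp$ on $N$, where $\kappa$ is smooth and depends smoothly on $x$. Therefore
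$$
 X\sigma_x=\langle(\nabla_vY)^\perp,v\rangle=-\kappa\langle Y,v\rangle\sigma_x .
$$
Use Lemma \ref{l:onto} to solve $Xh_x=i\omega(v)+\kappa\langle Y,v\rangle$. Then $Xw_x=0$. Also $w_x\in\HH_0$, because $z\sigma_x$ is a polynomial in $z$.

Transport the frame at $x$ parallel along the rays from $x$, and let $z_x$ be the fiber coordinate of the new frame. Its connection form vanishes on $Y$, so it equals $\mu\sigma_x$ for a smooth function $\mu$ on $N$. Hence $Xz_x=-fw_x$, where $f=i\mu(z_x/z)e^{-h_x}\in\HH_0$. Solve $Xk=f$ with $k\in\HH_0$ and put $\zeta_x=z_x+kw_x$.
\end{proof}

A smooth closed curve $\Gamma\subset N$ \emph{surrounds} $x$ if it meets every ray from $x$ once and transversally. We orient it counterclockwise. In the coordinates $(s,\xi)$ of $\Gamma$, the circle $\Lambda_x$ is the graph of $\rho_x(s)=\pd_sd(x,\Gamma(s))$.

\begin{lemma}\label{l:m}
Let $\Gamma$ surround $x$. Over $\Gamma$, for $|\Re\alpha|<\pi/2$ and $\Im\alpha\ge0$, one has
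\begin{equation}\label{e:m}
 w_x=(\xi-\rho_x(s))\,m_x(s,\xi),
\end{equation}
where $m_x$ is smooth, holomorphic in $\xi$ and nowhere zero. Along every real graph $\xi=\xi(s)$ with $|\xi|<\ell$, the function $m_x$ has winding number $1$. On $\Lambda_x\cong S_xN$,
\begin{equation}\label{e:leray}
 \frac{ds}{m_x}=\frac{d\varphi}{z\,e^{h_x(x,z)}} .
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha_x$ be the value of $\alpha$ for the ray from $x$. Then
$$
 m_x=ze^{h_x}\,\frac{d(x,\Gamma(s))}{\ell(s)}\cdot
 \frac{\cos\frac12(\alpha-\alpha_x)}{\cos\frac12(\alpha+\alpha_x)} .
$$
This gives the first two claims, since an outward vector field along $\Gamma$ turns once.

At points of $\Lambda_x$ we have $d\xi\wedge ds=dw_x\wedge ds/m_x$. Hence the restriction of $ds/m_x$ to $\Lambda_x$ does not depend on $\Gamma$. To obtain \eqref{e:leray}, let $\Gamma$ be a geodesic circle about $x$ parametrized by the polar angle, and send its radius to $0$.
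\end{proof}

\section{Unique continuation of holomorphy}\label{s:uc}

Let $N$ be a simple surface and let $\Gamma$ surround $x_*\in N^\circ$. For a small $\de>0$ put
$$
 \Omega_s=\{\xi:\ |\xi-\rho_{x_*}(s)|\le\de,\ \Im\xi\ge0\},\qquad
 \Omega=\{(s,\xi):\ \xi\in\Omega_s\}.
$$
The real points of $\Omega$ form an annulus $A$ around $\Lambda_{x_*}$ in the space of geodesics.

\begin{proposition}\label{p:uc}
The point $x_*$ has a neighborhood $V$ with the following property. Let $a$ be a smooth function on $A$ that has a continuous extension to $\Omega$, holomorphic in $\xi$. If the first integral $a$ is holomorphic over a nonempty open subset of $V$, then it is holomorphic over all of $V$.
\end{proposition}

The idea is to push the circle $\Lambda_x=\{w_x=0\}$ into $\Im\xi>0$. The Fourier coefficients of $a$ at $x$ then become limits of residue integrals, and these are analytic in the function that defines the displaced circle.

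Polynomials in $\zeta_{x_*}$ approximate $ze^{h_{x_*}}$ uniformly on $S_{x_*}N$. So by \eqref{e:leray} there is $\beta_0\in\A(N)$ with $\Re(\beta_0/m_{x_*})>0$ on $\Lambda_{x_*}$. Equip $\A(N)$ with the sup-norm. After decreasing $\de$, choose a small disc $V$ about $x_*$ and an open ball $\B\subset\A(N)$ about $\beta_0$ such that, for all $x\in\overline V$ and $\beta\in\B$, the curve $\Gamma$ surrounds $x$ and
\begin{equation}\label{e:pos}
 |\rho_x-\rho_{x_*}|<\de/2,\qquad \Re(\beta/m_x)>0\ \text{ on }\Omega .
\end{equation}

Let $\PP$ be the set of $f\in\A(N)$ with the following properties: $f\ne0$ on $SN$; $f$ has exactly one zero, counting multiplicity, in each fiber disc; and over $\Gamma(s)$ this zero is an interior point $c_f(s)$ of $\Omega_s$. By Rouch\'e's theorem $\PP$ is open.

\begin{lemma}\label{l:P}
There is $t_0>0$ such that $f=w_x-it\beta\in\PP$ for all $x\in V$, $\beta\in\B$ and $0<t\le t_0$. Moreover $c_f=\rho_x+O(t)$, and $w_x+it\beta$ has no zeros in $\Omega$.
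\end{lemma}

\begin{proof}
On $\Omega$ we have $w_x\mp it\beta=m_x(\xi-\rho_x\mp it\beta/m_x)$. By \eqref{e:pos}, the imaginary part of the second factor shows that $f\ne0$ on $A$ and $w_x+it\beta\ne0$ on $\Omega$. On the unit vectors whose geodesics are not in $A$, the function $|w_x|$ is uniformly bounded away from $0$. So $f\ne0$ on $SN$ for small $t$.

The winding number of $f$ is therefore the same on all fibers. On $S_xN$ we have $f=-it\beta$, and $\Re(\beta/ze^{h_x})>0$ by \eqref{e:leray} and \eqref{e:pos}. So the winding number is $1$.

For small $t$ the map $\xi\mapsto\rho_x(s)+it\beta/m_x$ sends $\Omega_s$ into its interior. It has a fixed point, which is the required zero.
\end{proof}

Let $a$ be as in the proposition, holomorphic over a nonempty open set $O\subset V$. Fix $b\in\A(N)$ and put $q=ab\eta^2$. For $f\in\PP$ define
\begin{equation}\label{e:R}
 R(f)=\int_\Gamma\frac{q}{\pd_\xi f}(s,c_f(s))\,ds
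 =\frac1{2\pi i}\int_\Gamma\oint_{\pd\Omega_s}\frac qf\,d\xi\,ds .
\end{equation}
The last expression shows that $R$ is holomorphic along every complex line. Hence, if $R$ vanishes near a point of $\PP$, it vanishes on every ball in $\PP$ containing that point, and so on the whole connected component.

\begin{lemma}\label{l:vanish}
If $x\in O$ and $\beta\in\B$, then $R(w_x-it\beta)=0$ for all sufficiently small $t>0$.
\end{lemma}

\begin{proof}
Write $f_\tau=w_x-\tau\beta$. For small nonzero imaginary $\tau$ let
$$
 I(\tau)=\int_A\frac q{f_\tau}\,d\xi\,ds .
$$
Let $J(\tau)$ be the same integral with the diameter of each half-disc $\Omega_s$ replaced by its semicircle. Since $w_x\ne0$ on the semicircles, $J$ is holomorphic in a full neighborhood of $\tau=0$. By Lemma \ref{l:P} and the residue theorem,
\begin{equation}\label{e:jump}
 I(-it)=J(-it),\qquad I(it)=J(it)+2\pi i\,R(f_{it}).
\end{equation}

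Let $\tilde B\subset O$ be a small closed geodesic disc centered at $x$. Since $q$ is holomorphic over $\tilde B$, the construction can be repeated with $x$ in place of $x_*$, with $\pd\tilde B$ in place of $\Gamma$, and with a smaller $\de$. The positivity in \eqref{e:pos} carries over by \eqref{e:leray}. We obtain $\tilde A,\tilde I,\tilde J,\tilde R$, which also satisfy \eqref{e:jump}.

The integrals $I$ and $\tilde I$ have the same integrand and the same measure. Both $A$ and $\tilde A$ are neighborhoods of $\Lambda_x$, so $|w_x|$ is bounded away from $0$ on their symmetric difference. Hence $I-\tilde I$ is the restriction of a function holomorphic near $\tau=0$. By the first identity in \eqref{e:jump}, this function is $J-\tilde J$. The second identity then gives $R(f_{it})=\tilde R(f_{it})$.

Now $q/f_{it}$ is a smooth first integral on $S\tilde B$, so the $2$-form $(q/f_{it})\,d\lambda$ is closed. By Stokes' theorem,
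$$
 \int_{\pd\tilde B}\oint_{|z|=1}\frac q{f_{it}}\,d\tilde\xi\,d\tilde s=0,
$$
where $\tilde\xi=\langle v(z),\pd_{\tilde s}\rangle$. In each fiber disc the form $d\tilde\xi$ has a double pole at $z=0$, which is cancelled by the factor $\eta^2$ of $q$. The only remaining pole is the zero of $f_{it}$. So the left-hand side equals $2\pi i\,\tilde R(f_{it})$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:uc}]
Fix $x_0\in O$. By Lemma \ref{l:vanish} and analyticity in $t$, the function $R$ vanishes on the open set $w_{x_0}-it_0\B$. This set meets the connected set
$$
 \{w_x-it\beta_0:\ x\in V,\ 0<t\le t_0\}\subset\PP,
$$
so $R$ vanishes on the latter too. Fix $x\in V$ and let $t\to0$ in the first expression in \eqref{e:R}. By \eqref{e:m} and \eqref{e:leray},
$$
 0=\int_{\Lambda_x}q\,\frac{ds}{m_x}=\int_{S_xN}a\,e^{2h-h_x}\,b\,z\,d\varphi .
$$
This holds for every $b\in\A(N)$. Taking $b=\zeta_x^k$, $k\ge0$, we see that $ae^{2h-h_x}$ has no negative modes at $x$. Hence neither does $a$.
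\end{proof}

\section{One-sided extensions along geodesics}\label{s:ext}

The surface $M_1$ is not assumed simple, so we will apply Proposition \ref{p:uc} in a thin simple domain. The next proposition provides the one-sided extension on a curve $\Gamma$ inside that domain. It is an edge-of-the-wedge statement in the spirit of \cite{AH,BT2}. We include a proof because we need it up to the endpoints.

\begin{proposition}\label{p:ext}
Let $\ga\colon[0,L]\to M^\circ$ be an embedded geodesic without conjugate points in an oriented surface $M$. Let $C_0,C_1$ be curves crossing $\ga$ transversally at its endpoints, and let $S$ be a thin closed strip along $\ga$ between them. Suppose that a first integral $a$, defined near $\dot\ga$, is one-sided over $C_0$ at $\dot\ga(0)$ and over $C_1$ at $\dot\ga(L)$.

Then $a$ is one-sided over $S$ at $\dot\ga(t)$ for all $t\in[0,L]$. The domain of the extension depends on the domains in the hypothesis, but not on $a$.
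\end{proposition}

\begin{proof}
Take a simple neighborhood $N$ of $\ga$ and a point $o\in N^\circ$ on the backward extension of $\ga$. Use polar coordinates $(r,\theta)$ about $o$, with $\theta=0$ on $\ga$. In this proof $\alpha$ denotes the angle from $\pd_r$ to $v$.

On the space of geodesics, $dw_o(\ga)$ annihilates the tangent line of $\Lambda_o$. So a suitable constant multiple $W$ of $w_o$ has a real differential at $\ga$, and
$$
 W=\alpha\,m(r,\theta,\alpha),\qquad m(r,0,0)>0 .
$$
Near $\dot\ga$ put $\Theta=-i\log(\zeta_o/\zeta_o(\ga))-cW$. Then $\Theta=\theta$ for $\alpha=0$, and the constant $c$ can be chosen so that $d\Theta(\ga)$ is real. Thus $Z=(\Theta,W)$ is a pair of first integrals, holomorphic in $\alpha$ for $\Im\alpha\ge0$, and $dZ(\ga)$ is a real isomorphism.

\smallskip\emph{Approximation.} We follow Baouendi and Treves \cite{BT1}. Let $K$ be a small disc about $\ga$ in the space of geodesics, oriented by $dZ(\ga)$. Define entire functions of $u\in\mathbb C^2$ by
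$$
 a_k(u)=\frac k\pi\int_K a\,e^{-k(u-Z)^2}\,d\Theta\wedge dW,
$$
where $u^2=u_1^2+u_2^2$. In the coordinates $(s,\xi)$ of $C_j$ the integrand extends holomorphically in $\xi$. So $K$ may be replaced by the surface $\{(s,\xi+i\ep\chi(s,\xi))\}$, where $\chi\ge0$ is a cutoff supported inside $K$ and equal to $1$ near $\ga$.

Choose $K$ small, and then $\ep\ge0$ small. On this surface $Z$ is $C^1$-close to a real affine isomorphism. Hence any two of its values satisfy $\Re(Z-Z')^2\ge\frac12|Z-Z'|^2$, and the Gaussian kernel is an approximate identity, uniformly in $\ep$. It follows that $a_k\circ Z\to a$ uniformly on compact neighborhoods $K_0$ of $\dot\ga(0)$ in $C_0\times\DD$ and $K_1$ of $\dot\ga(L)$ in $C_1\times\DD$. These neighborhoods do not depend on $a$.

\smallskip\emph{Maximum principle.} We claim that $\dot\ga([0,L])$ has a neighborhood in $S\times\DD$ on which every entire function $b$ of $Z$ satisfies
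\begin{equation}\label{e:max}
 |b|\le\max_{K_0\cup K_1}|b| .
\end{equation}
Granting this, the functions $a_k\circ Z$ converge uniformly on that neighborhood, and their limit is the desired extension.

Fix a small $\de>0$ such that $|\arg m|\le\pi/8$ over $S$ for $|\theta|,|\alpha|\le\de$. Let $Q=S\cap\{|\theta|\le\de\}$. For small $\tau\ne0$ with $|\arg\tau-\pi/2|\le\pi/4$, consider the first integral $f=W-\tau(\de^2-\Theta^2)$. Write $\Theta^2=\theta^2+\alpha\,n(r,\theta,\alpha)$. The equation $f=0$ becomes
$$
 \alpha=\frac{\tau(\de^2-\theta^2)}{m+\tau n}.
$$
Over each point of $Q$, the right-hand side is a contraction of the half-disc $\{|\alpha|\le\de,\ \Im\alpha\ge0\}$ into itself. Its fixed point $\alpha(r,\theta)=O(\tau)$ is continuous on $Q$ and vanishes for $\theta=\pm\de$. For $|\theta|<\de$ it is smooth and $\Im\alpha>0$.

Let $z=z(y)$, $y\in Q$, be the corresponding section of $Q\times\DD$, and let $\mathbf v=v(z(y))$, a complex vector field on $Q$. The equations $Xf=Xb=0$ persist for $|z|<1$ by analytic continuation. Comparing $Xf=0$ with the derivative of $f(y,z(y))=0$ along $\mathbf v$, and using $\pd_zf\ne0$, we find that the derivative of $z(y)$ along $\mathbf v$ equals $Xz$. Hence $b(y,z(y))$ is annihilated by $\mathbf v$.

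Inside $Q$ the vectors $\mathbf v$ and $\bar{\mathbf v}$ are independent. So $b(y,z(y))$ is holomorphic for some conformal structure, and its modulus attains its maximum on $\pd Q$. On the sides $\theta=\pm\de$ it is constant, since there the section is tangent to a geodesic. Thus the maximum is attained over $C_0\cup C_1$. This proves \eqref{e:max} on the section, provided that $\de$ and $\tau$ are small.

Every point $(r,0,i\ep)$ over $S$ with small $\ep>0$ lies on such a section: take for $\tau$ the value of $W/(\de^2-\Theta^2)$ at this point. Now repeat the argument, with the same $b$, for every geodesic close to $\ga$, choosing $o$ on that geodesic. By Lemma \ref{l:w} the corresponding functions $W,\Theta$ vary continuously, so $\de$ and the bound on $\ep$ can be chosen uniformly. The resulting points, together with their limits as $\ep\to0$, fill a neighborhood of $\dot\ga([0,L])$ in $S\times\DD$.
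\end{proof}

\section{Determination of the metric}\label{s:metric}

Let $M_1,M_2$ be as in Theorem \ref{t:main}, with $E$ and $\phi$ as in Section \ref{s:poles}. Since $E\ne\emptyset$, both surfaces are discs. We orient them compatibly with $F$.

Regard $a\in\A(M_2)$ as a function of the exit coordinates $(s,\xi)$ on $F$, where $|\xi|<\ell_2(s)$. The same function of $(s,\xi)$ defines a first integral $\hat a$ on those geodesics of $M_1$ that exit with $|\xi|<\ell_2(s)$. It has two properties.
\begin{enumerate}
\item[(i)] $\hat a$ is one-sided over $F$ at the exit vectors of these geodesics, because this condition does not involve the metric.
\item[(ii)] $\hat a$ is holomorphic over every open set or smooth regular curve contained in $E$. This follows from Lemma \ref{l:rot}, since the rays with directions $v_1(x,s)$ and $v_2(\phi(x),s)$ have the same exit coordinates $(s,\pd_sr^1_x)$.
\end{enumerate}

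The next lemma is a converse to (ii). Its last step is related to Yi's criterion \cite{Yi} for isometry in dimensions $n\ge3$, which is stated in terms of critical points of $r^2_y-r^1_x$.

\begin{lemma}\label{l:pencil}
Let $x$ be a pole of $M_1$ with $|\pd_sr^1_x|<\ell_2$. If $\hat a$ is holomorphic over $x$ for every $a\in\A(M_2)$, then $x\in E$.
\end{lemma}

\begin{proof}
Identify $F$ with $S_xM_1=\{|z|=1\}$ by $s\mapsto v_1(x,s)$. For $y\in M_2^\circ$ put $u_y=r^1_x-r^2_y$. Apply Lemma \ref{l:m} with $N=M_2$ and $\Gamma=F$. On $S_xM_1$ we get $\hat w_y=u_y'm$, where $m$ has no zeros and has winding number $1$. Choose a holomorphic function $k$ on the circle with $\Im k=\arg(m/z)$. Then $m=zpe^k$ with $p>0$, so $zpu_y'$ is holomorphic. Since $pu_y'$ is real, it is a trigonometric polynomial of degree at most $1$.

Suppose that $x\notin E$. Then no $u_y$ is constant, so every $u_y'$ changes sign. Hence $u_y'$ has exactly two zeros, and $u_y''$ is positive at one of them and negative at the other. Thus the continuous function $u_y''(s)$ takes both signs and never vanishes on the set
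$$
 \{(s,y)\in F\times M_2^\circ:\ u_y'(s)=0\}.
$$
But $u_y'(s)=0$ means that $y$ lies on the geodesic of $M_2$ with exit coordinates $(s,\pd_sr^1_x)$. So this set is a continuous image of $F\times(0,1)$ and is connected, a contradiction.
\end{proof}

\begin{lemma}\label{l:open}
Let $B\subset E$ be a small open geodesic disc whose closure lies in $M_1^\circ$. Then every point $x_*\in\pd B$ is an interior point of $E$.
\end{lemma}

\begin{proof}
Since $E$ is closed, $x_*\in E$, and so $x_*$ is a pole. Let $\ga$ be the union of the two rays from $x_*$ tangent to $\pd B$. It is an embedded geodesic with endpoints $p,q\in F$.

We first check that $\ga$ has no conjugate points. Let $L_i=d_i(\cdot,p)+d_i(\cdot,q)$. By Lemma \ref{l:rot}, $\phi|_B$ is a Riemannian isometry onto its image and $L_1-L_2\circ\phi$ is constant on $B$. By continuity, $\grad L_2$ vanishes at $\phi(x_*)$, so this point lies on the geodesic of $M_2$ from $p$ to $q$. Also $\Delta L_1(x_*)=\Delta L_2(\phi(x_*))$.

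Each of these Laplacians is the index form of the broken Jacobi field that vanishes at $p,q$ and equals the unit normal at the break point. The second one is positive because $M_2$ is simple. On $\ga$, such a broken field is orthogonal, with respect to the index form, to the normal fields vanishing at $p,x_*,q$. On the latter fields the form is positive definite because $x_*$ is a pole. Hence the index form of $\ga$ is positive definite, as claimed.

Extend $M_1$ beyond $F$ arbitrarily, and let $N$ be a simple neighborhood of $\ga$ given by Lemma \ref{l:tube}. For a direction $\theta$ at $x_*$, let $T_N(\theta)$ and $T_F(\theta)$ be the exit times from $N$ and from $M_1$. Near the two directions of $\ga$ we have $T_N>T_F$. Choose a smooth function $T$ with $0<T\le\min\{T_N,T_F\}$ and with $T=T_F$ near these two directions. The curve $\Gamma$ with polar equation $r=T(\theta)$ lies in $N\cap M_1$ and surrounds $x_*$.

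Let $a\in\A(M_2)$. We claim that $\hat a$ is one-sided over $\Gamma$ at every outgoing radial vector. For the two rays forming $\ga$, this is (i). Every other ray is transversal to $\pd B$. So the ray, or its backward extension, meets $B$ arbitrarily close to $x_*$. Take a transversal curve $C_0\subset B$ at such a point, before the ray reaches $\Gamma$, and let $C_1\subset F$ be an arc at the end of the ray. If $C_0$ is close enough to $x_*$, the segment between these curves is embedded and has no conjugate points. By (i), (ii) and Proposition \ref{p:ext}, the claim follows.

The domains of these extensions do not depend on $a$. By compactness, all functions $\hat a$ extend to one and the same set $\Omega$ as in Section \ref{s:uc}. They are holomorphic over $B$. By Proposition \ref{p:uc}, they are holomorphic over a common neighborhood of $x_*$. All points $x$ near $x_*$ are poles with $|\pd_sr^1_x|<\ell_2$, so they belong to $E$ by Lemma \ref{l:pencil}.
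\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The interior $E^\circ$ of $E$ is nonempty. Suppose that $E^\circ\ne M_1^\circ$. Take a point of $E^\circ$ close to a point of $\pd E^\circ\cap M_1^\circ$, and let $B$ be the largest open disc about it contained in $E^\circ$. Then $\pd B\not\subset E^\circ$, contrary to Lemma \ref{l:open}. Hence $E=M_1^\circ$.

The map $\phi$ extends to a distance preserving map $M_1\to M_2$ with $\D^2\circ\phi=\D^1$. By the first part of Lemma \ref{l:poles}, it fixes every point of $F$. A continuous map of discs that is the identity on the boundary is onto. Finally, $\phi=\exp_{\phi(x)}\circ\,d_x\phi\circ\exp_x^{-1}$ for any $x\in M_1^\circ$. So $\phi$ is a diffeomorphism up to the boundary and a Riemannian isometry.
\end{proof}

\begin{example}\label{ex}
The simplicity of $M_2$ cannot be dropped. Let $f$ be a smooth nondecreasing function on $[0,7]$ such that $f(r)=r$ near $0$, $f=1$ on $[2,6]$, and $f'(7)>0$. Let $\psi\ge0$ be a nonzero smooth function supported in $(0,1)$. On the disc $r\le7$ consider the metrics
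$$
 g_i=dr^2+f_i(r)^2d\theta^2,\qquad f_i(r)=f(r)+\psi(r-2i),\quad i=1,2 .
$$
Both have a strictly convex boundary. They are not isometric, since the curves equidistant from the boundary have different lengths.

Points $x$ near the center are poles for both metrics. A ray from such a point has a small Clairaut constant $c$. It crosses the annulus $2\le r\le6$ in time $\int_2^6(1-c^2f_i^{-2})^{-1/2}dr$ and turns by the angle $\int_2^6cf_i^{-2}(1-c^2f_i^{-2})^{-1/2}dr$. Neither integral depends on $i$. Hence $r^1_x=r^2_x$ for all $x$ near the center.
\end{example}

\subsection{Stability}
Under a priori bounds, finitely many inexact measurements from a small region determine the whole metric approximately.

\begin{proposition}
Let $\mathcal G_1,\mathcal G_2$ be $C^\infty$-compact sets of metrics on the disc $M$. Assume that the metrics in $\mathcal G_1$ have a strictly convex boundary and that those in $\mathcal G_2$ are simple. For all $\ep,\rho>0$ and $k\in\mathbb N$ there is $\de>0$ with the following property.

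Let $g_i\in\mathcal G_i$, and let $Y$ be a $\de$-net in a $g_1$-ball of radius $\rho$. Suppose that $\D^1(Y)$ lies in the $\de$-neighborhood of $\D^2(M)$ in the sup-norm. Then $\|\phi^*g_2-g_1\|_{C^k}<\ep$ for some diffeomorphism $\phi$ fixing $\pd M$.
\end{proposition}

\begin{proof}
Otherwise there are counterexamples $(g_{1,j},g_{2,j})$ with $\de_j\to0$. Pass to a subsequence along which the metrics and the centers of the balls converge. Distances converge uniformly, so the limit metrics satisfy the hypotheses of Theorem \ref{t:main}. If $\phi$ is the resulting isometry, then $\phi^*g_{2,j}-g_{1,j}\to0$ in $C^\infty$, a contradiction.
\end{proof}

\section{Sources on a curve}\label{s:curve}

We use the case of functions on surfaces in the local injectivity theorem of \cite{Pa}; see also \cite{Loc}. It reads as follows.

\smallskip\emph{Let a smooth curve in a Riemannian surface have nonzero geodesic curvature at a point $p$. If a smooth function has zero integrals over all short geodesic chords of the curve near $p$, then it vanishes near $p$ on the side containing these chords.}

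\begin{proof}[Proof of Theorem \ref{t:curve}]
We have $U\subset E$. Choose $p\in U$ where the geodesic curvature is nonzero, and shrink $U$ to a short arc through $p$. Let $N$ be a small simple disc about $p$ consisting of poles $x$ with $|\pd_sr^1_x|<\ell_2$. For large $k$, let $O_k$ be the open part of the disc of radius $1/k$ about $p$ that lies on the side of the chords.

Let $q$ be a first integral on $SN$ that is holomorphic over $U\cap N$. We claim that $q$ is holomorphic over some $O_k$. Let $u$ be the sum of the negative odd modes of $q$. The odd part $q_{\rm odd}$ is a first integral, so $Xu=-X(q_{\rm odd}-u)$. The left-hand side has only modes $\le0$ and the right-hand side only modes $\ge0$. So $Xu$ is a function $f$ on $N$. Since $u=0$ over $U$, the integrals of $f$ over short chords vanish. By the quoted theorem, $f=0$ on some $O_j$. Hence $u$ vanishes along all chords lying in $O_j$.

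If $k$ is large, then at each $y\in O_k$ the directions of such chords contain an arc of $S_yN$. The function $\bar u$ is holomorphic over $y$ and vanishes on this arc, so it vanishes on $S_yN$. Thus $q_{\rm odd}$ is holomorphic over $O_k$.

Apply the same argument to $q\eta$, where $\eta=ze^h\in\A(N)$ is odd. We find that $q_{\rm even}\eta$ is holomorphic over some $O_k$. There all modes of $q_{\rm even}$ are at least $-1$, and hence at least $0$. This proves the claim.

By (ii), the claim applies to $\hat a$ for every $a\in\A(M_2)$. So the Fr\'echet space $\A(M_2)$, with the $C^\infty$ topology, is the union of the closed subspaces
$$
 \{a:\ \hat a\text{ is holomorphic over }O_k\}.
$$
By Baire's theorem one of them is the whole space. Lemma \ref{l:pencil} now gives $O_k\subset E$, and Theorem \ref{t:main} applies.
\end{proof}

\end{document}
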